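\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\oX}{\overline{X}}
\newcommand{\wC}{\widetilde{C}}
\newcommand{\ddbar}{\sqrt{-1}\,\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Einstein metrics of finite volume]{Einstein metrics of finite volume\\ on Euclidean spaces}
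\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C25; Secondary 14R10, 32Q20, 14M25}
\keywords{K\"ahler--Einstein metrics, finite volume, contractible varieties}

\begin{abstract}
  We show that for every $k\ge2$ the standard $\bR^{4k}$ carries
  infinitely many complete irreducible Einstein metrics of finite
  volume and bounded curvature. They are K\"ahler--Einstein metrics on
  new contractible affine varieties, defined by trinomial equations
  with a unimodular matrix of exponents.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a complete noncompact Einstein manifold of finite
volume. By the theorems of Myers and of Calabi and Yau \cite{Yau76}
the Einstein constant is negative, and we scale the metric so that
$\Ric=-g$. If $\dim M\le3$, or more generally if $g$ is locally
symmetric, then the universal cover has infinite volume and $\pi_1(M)$
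is infinite. The question we address is whether finite volume forces
any topology at all in general: can $M$ be diffeomorphic to $\bR^m$?

Under weaker curvature conditions it can. Euclidean spaces have
complete metrics of finite volume with bounded curvature \cite{CG85},
and for $m\ge3$ also with negative Ricci curvature \cite{Loh94}.
Einstein metrics of finite volume have been obtained from lattices,
from Dehn filling \cite{And06,Bam12}, and from pairs with positive log
canonical class \cite{Kob84,Kob85,TY87}, but we know of no example on
$\bR^m$ in the literature. Ours come from the following varieties.

\begin{construction}\label{con:main}
  Fix $n\ge2$ and positive integers $a_i,b_i$, $i\in\bZ/2n$, called
  \emph{the weights}. On $\bC^{2n}$ with coordinates $y_i$,
  $i\in\bZ/2n$, consider the monomials $m_i=y_{i-1}^{b_i}y_i^{a_i}$,
  and put
  \begin{displaymath}
    X=\{\,m_i+m_{i+n}=1\ \text{ for } i=1,\dotsc,n\,\}\subset\bC^{2n}.
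  \end{displaymath}
  Let $A=\prod a_i$ and $B=\prod b_i$. We always assume that
  $A-B=\pm1$. The weights are \emph{admissible} if moreover all of
  them are at least $3$ and $\sum_i|a_i/b_i-1|<\frac12$.
\end{construction}

We prove that $X$ is contractible when $n$ is even, and that for
admissible weights it has an orbifold compactification with ample log
canonical class. This gives:

\begin{theorem}\label{thm:main}
  Let $n\ge4$ be even. The standard smooth $\bR^{2n}$ carries a
  sequence of complete metrics with $\Ric=-g$, bounded curvature and
  holonomy $U(n)$, whose volumes strictly increase to $(2\pi)^n$. For
  $n=2$ there is such a sequence on contractible $4$-manifolds.
\end{theorem}

Thus the answer is positive in all dimensions $m=8,12,16,\dotsc$. We
do not settle the other dimensions $m\ge4$; see Remark~\ref{rem:limits}.

The closest earlier work concerns $n=2$. Contractible surfaces of log
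general type go back to Ramanujam \cite{Ram71}. Ours are obtained by
cutting the cycles of a line arrangement, as in tom Dieck--Petrie
\cite{tDP93} and Miyanishi--Sugie \cite{MS91}. The log Miyaoka--Yau
inequality was applied to such surfaces in \cite{MT92}. The metrics
for $n=2$, and so reducible metrics on the products of these surfaces,
can be assembled from this theory and \cite{Kob85}, although we have
not seen this stated. The new ingredient here is the series of
contractible varieties for $n\ge4$, which are not products; see
\cite{Zai98} for the classical constructions of exotic affine spaces.
Cyclic chains of monomials were used by Koll\'ar \cite{Kol08} to
produce rational homology projective spaces. We record the divisors
added to an arrangement complement in a weight matrix, as Alexeev and
Liu \cite{AL19} do for surfaces.

\section{The weight matrix and a cover by homotopy tori}
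\label{sec:cover}

We view $\bZ/2n$ as the set of vertices of a cycle, whose \emph{edge}
$i$ joins $i$ to $i+1$. The monomials are attached to the vertices and
the variables to the edges.

\begin{definition}
  Let $e_i$ be the standard basis of $\bZ^{2n}$. The \emph{weight
    vector} of the edge $i$ is $v_i=a_ie_i+b_{i+1}e_{i+1}$. It lists
  the orders of vanishing of the monomials along $y_i=0$. The
  \emph{weight matrix} $W$ has the rows $v_i$.
\end{definition}

One has $\det W=A-B=\pm1$. So the $m_i$ form a basis of the characters
of the torus $T=(\bC^*)^{2n}$, and the $v_i$ form a basis of
$\bZ^{2n}$. Put
\begin{displaymath}
  E_i=X\cap\{y_i=0\},\qquad U=X\cap T,\qquad
  t=(m_1,\dotsc,m_n)\colon X\to\bC^n.
\end{displaymath}
Then $U$ is the preimage of $(\bC\setminus\{0,1\})^n$, and $t$ maps it
isomorphically onto this set.

\begin{lemma}\label{lem:smooth}
  The variety $X$ is smooth and irreducible of dimension $n$. Each
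  $E_i$ is a smooth irreducible divisor, and
  $E_i\cap E_{i+n+1}=\emptyset$.
\end{lemma}
\begin{proof}
  The subtorus $T'=\{m_i=m_{i+n}\text{ for all }i\}\simeq(\bC^*)^n$
  rescales the $n$ polynomials $f_i=m_i+m_{i+n}$ independently. Hence
  the action identifies $T'\times X$ with the open set
  $\{f_1\dotsm f_n\ne0\}$, and $T'\times E_i$ with its intersection
  with the hyperplane $y_i=0$. This intersection is nonempty because
  $m_j$ and $m_{j+n}$ have no variable in common. At a point of
  $E_i\cap E_{i+n+1}$ both $m_{i+1}$ and $m_{i+n+1}$ would vanish.
\end{proof}

\begin{example}\label{ex:weights}
  For an integer $q\ge5$ set
  \begin{displaymath}
    a_1=q,\quad b_1=q-1,\qquad
    a_i=q^{2^{i-2}},\quad b_i=a_i+1\quad(2\le i\le 2n).
  \end{displaymath}
  The product $B=(q-1)(q+1)(q^2+1)\dotsm$ telescopes to $A-1$. Also
  \begin{displaymath}
    \sum_i\left|\frac{a_i}{b_i}-1\right|=\sum_i\frac1{b_i}
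    <\frac1{q-1}+\sum_{r\ge1}\frac1{q^r}=\frac2{q-1}\le\frac12 .
  \end{displaymath}
  So these weights are admissible, and the least of them is $q-1$.
\end{example}

\begin{definition}
  A subset $\sigma\subset\bZ/2n$ is \emph{one-sided} if it contains no
  pair $\{j,j+n\}$. Its \emph{arcs} are its connected components in
  the cycle, and its \emph{gaps} are the pairs $\{j,j+n\}$ disjoint
  from it. For one-sided $\sigma$ we define
  \begin{displaymath}
    X_\sigma=\{y\in X\mid \re m_j>\tfrac13\text{ for all }j\notin\sigma\},
    \qquad
    N_\sigma=\bZ^\sigma/\langle v_i\mid i,\,i+1\in\sigma\rangle .
  \end{displaymath}
\end{definition}

The open sets $X_\sigma$ cover $X$, and
$X_\sigma\cap X_{\sigma'}=X_{\sigma\cap\sigma'}$. The group $N_\sigma$
is the direct sum of the groups $N_\alpha$ over the arcs $\alpha$ of
$\sigma$.

\begin{lemma}\label{lem:tori}
  The set $X_\sigma$ is homotopy equivalent to a torus with
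  fundamental group $N_\sigma$. In particular $N_\alpha\simeq\bZ$ for
  each arc $\alpha$. For $\sigma'\subset\sigma$, the map of
  fundamental groups is induced by the inclusion
  $\bZ^{\sigma'}\subset\bZ^\sigma$.
\end{lemma}
\begin{proof}
  Let $Y_\sigma\subset\bC^{2n}$ be given by $m_j=1$ for all
  $j\notin\sigma$. Then $T_\sigma=T\cap Y_\sigma$ is a torus with
  coordinates $m_i$, $i\in\sigma$. Let $J$ be the set of edges with
  both ends in $\sigma$. The variables $y_i$ with $i\in J$ do not
  occur in the equations of $Y_\sigma$, and the other variables are
  invertible on $Y_\sigma$. Therefore
  \begin{equation}\label{eq:split}
    Y_\sigma=\bC^J\times G_\sigma,\qquad
    T_\sigma=(\bC^*)^J\times G_\sigma
  \end{equation}
  for a group $G_\sigma$. The second equality shows that $G_\sigma$ is
  a torus and that $\pi_1(G_\sigma)=N_\sigma$. Its dimension
  $|\sigma|-|J|$ is the number of arcs.

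  For $y\in X_\sigma$ let $h\in T$ be the element with $m_i(h)=1$ for
  $i\in\sigma$ and $m_j(h)=m_j(y)$ for $j\notin\sigma$. Associate to
  $y$ the point $h^{-1}y$, together with the value of one monomial
  from each gap. This identifies $X_\sigma$ with the product of
  \begin{displaymath}
    Y'_\sigma=\{y\in Y_\sigma\mid \re m_i<\tfrac23\text{ for }i\in\sigma\}
  \end{displaymath}
  and of $n-|\sigma|$ strips $\frac13<\re z<\frac23$. The elements of
  $T_\sigma$ which multiply all $m_i$, $i\in\sigma$, by $s\in(0,1]$
  map $Y'_\sigma$ to itself, and for small $s$ they carry any given
  compact subset of $Y_\sigma$ into $Y'_\sigma$. Thus
  $Y'_\sigma\subset Y_\sigma$ is a homotopy equivalence.

  Finally, $X_\sigma\cap U$ is a product of strips and punctured
  half-planes, and $e_i$ is represented in it by a loop around
  $m_i=0$. This description is compatible with the inclusions.
\end{proof}

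\begin{corollary}\label{cor:pi1}
  The variety $X$ is simply connected.
\end{corollary}
\begin{proof}
  Take the base point in $X_\emptyset$. By van Kampen's theorem,
  $\pi_1(X)$ is generated by the images $g_i$ of the classes $e_i$.
  Lemma~\ref{lem:tori} for sets with two elements shows that $g_i$
  commutes with $g_j$ for $j\ne i+n$, and that
  $g_i^{a_i}g_{i+1}^{b_{i+1}}=1$. Hence $g_i^{a_i}$ is a power of
  $g_{i+1}$ and $g_i^{b_i}$ is a power of $g_{i-1}$, so both commute
  with $g_{i+n}$. As $a_i$ and $b_i$ are coprime, $g_i$ commutes with
  $g_{i+n}$ too. Thus $\pi_1(X)$ is a quotient of
  $\bZ^{2n}/\langle v_i\rangle=0$.
\end{proof}

\section{Contractibility in even dimensions}
\label{sec:homology}

In this section $n$ is even. Fix a prime $p$. The substitution
$y_i\mapsto y_{-i-1}$ exchanges the roles of $A$ and $B$, so we may
assume that $p\nmid A$. In $\bF_p$ put
\begin{displaymath}
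  c_i=-\frac{b_{i+1}}{a_i},\qquad
  \lambda=\prod_{i\in\bZ/2n}c_i=\frac BA\ne1 .
\end{displaymath}
If $i,i+1\in\sigma$ then $e_i=c_ie_{i+1}$ in $N_\sigma\otimes\bF_p$.
So for an arc $\alpha$ with last vertex $j$, the line
$N_\alpha\otimes\bF_p$ is spanned by $e_j$.

One-sided sets are in bijection with the faces of the cube $[0,1]^n$:
the $i$-th coordinate is $0$ if $i\in\sigma$, is $1$ if
$i+n\in\sigma$, and is arbitrary otherwise. Apply the Mayer--Vietoris
resolution for
$\bC=\{\re z<\frac23\}\cup\{\re z>\frac13\}$ in each of the $n$
coordinates of $t$. By Lemma~\ref{lem:tori} we obtain a spectral
sequence
\begin{equation}\label{eq:ss}
  E^1_{r,w}=\bigoplus_{|\sigma|=n-r}\Lambda^w(N_\sigma\otimes\bF_p)
  \ \Longrightarrow\ H_{r+w}(X,\bF_p).
\end{equation}
Its first differential adds a vertex to $\sigma$ in all the ways that
keep it one-sided, with the signs of the cellular boundary of the
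cube. Denote the $w$-th row by $C^w$. Then $C^0$ is the chain complex
of the cube. We will show that $C^w$ is acyclic for $w\ge1$.

\begin{definition}
  A nonempty one-sided set $\mu$ is \emph{alternating} if in each of
  its gaps both vertices are adjacent to $\mu$.
\end{definition}

Such a gap can be written as $\{j,j+n\}$ with $j-1\in\mu$ and
$j+n+1\in\mu$. So $\mu$ is alternating exactly when the arcs of $\mu$
and of $\mu+n$ alternate along the cycle, with at most one vertex
between two consecutive arcs. Suppose that $\mu$ has $w$ arcs. The
translation by $n$ shifts the cyclic order of these $2w$ arcs by $w$
and exchanges the two kinds, so $w$ is odd. Since $w\le n$ and $n$ is
even, we get
\begin{equation}\label{eq:parity}
  w<n .
\end{equation}

Adding to $\mu$ either vertex of a gap prolongs one arc and gives an
alternating set again. Hence the lines
$\Lambda^w(N_\mu\otimes\bF_p)$, for the alternating sets $\mu$ with
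exactly $w$ arcs, span a subcomplex $C^w_{\rm alt}\subset C^w$.

\begin{lemma}\label{lem:reduce}
  For $w\ge1$ the complex $C^w/C^w_{\rm alt}$ is acyclic.
\end{lemma}
\begin{proof}
  The space $\Lambda^w(N_\sigma\otimes\bF_p)$ is a direct sum of lines
  indexed by the unions $\mu$ of $w$ arcs of $\sigma$. Add a vertex to
  $\sigma$. If it is not adjacent to $\mu$, then the line of
  $(\sigma,\mu)$ maps identically to a line with the same $\mu$.
  Otherwise it maps to zero or into a line with a larger $\mu$. So we
  may filter $C^w$ by $|\mu|$, and the associated graded complex is a
  direct sum of complexes $G(\mu)$ over the one-sided sets $\mu$ with
  $w$ arcs.

  Up to signs, $G(\mu)$ is a tensor product over the gaps of $\mu$.
  The factor of a gap has one generator of degree $1$, and one
  generator of degree $0$ for each of its vertices not adjacent to
  $\mu$. If $\mu$ is alternating, then $G(\mu)$ is the line which
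  $\mu$ contributes to $C^w_{\rm alt}$.

  If $\mu$ is not alternating, then some gap has exactly one vertex
  adjacent to $\mu$. Indeed, a gap with no such vertex lies in the
  interior of a maximal run of consecutive gaps in $\bZ/n$. As
  $\mu\ne\emptyset$, this run has an end, and the gap at the end is as
  required. The factor of such a gap is an isomorphism
  $\bF_p\to\bF_p$, so $G(\mu)$ is acyclic.
\end{proof}

\begin{lemma}\label{lem:alt}
  The complex $C^w_{\rm alt}$ is acyclic.
\end{lemma}
\begin{proof}
  We may assume that $w$ is odd and satisfies \eqref{eq:parity}. We
  first pass to an infinite cyclic cover. A \emph{position} is a
  strictly increasing sequence of integers $z=(z_l)_{l\in\bZ}$ with
  $z_{l+w}=z_l+n$. An index $l\in\bZ/w$ is \emph{free} if
  $z_l+1<z_{l+1}$. In that case, adding $1$ to all the terms with
  indices in this class gives a position $z+1_l$. A \emph{cell} is a
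  pair $(z,S)$, where $S$ is a set of free indices. We regard it as a
  cube of dimension $|S|$ with the lowest vertex~$z$.

  To a cell we associate the union of the intervals $(z_{l-1},z_l]$
  with $l$ even, from which the integers $z_l+1$ with
  $(l\bmod w)\in S$ are removed. Modulo $2n$ this is an alternating
  set with $w$ arcs. Conversely, an alternating set $\mu$ determines
  its cell up to the shift $\tau\colon(z_l)\mapsto(z_{l+2})$, since the
  $z_l$ are the last vertices of the arcs of $\mu$ and $\mu+n$, lifted
  to $\bZ$. This correspondence respects the faces. As a generator of
  the line of $\mu$ we take
  \begin{displaymath}
    e_{z_2}\wedge e_{z_4}\wedge\dotsb\wedge e_{z_{2w}},
  \end{displaymath}
  which is unchanged by $\tau$ because $w$ is odd.

  Each element of $S$ has an even representative $l$, unique modulo
  $2w$, and gives two faces. The face $(z,S\setminus l)$ prolongs an
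  arc backwards, and occurs in the differential with coefficient
  $\pm1$. The face $(z+1_l,S\setminus l)$ prolongs an arc forwards,
  and occurs with coefficient $\mp c_{z_l}$. Let $\wC$ be the complex
  with a basis of all cells and with these coefficients. Then
  \begin{equation}\label{eq:cover}
    0\to\wC\xrightarrow{\ \tau-1\ }\wC\to C^w_{\rm alt}\to0
  \end{equation}
  is exact.

  Order the positions termwise. We claim that if $z\le u$ and
  $z\ne u$, then some free index of $z$ has $z_l<u_l$. Indeed, if
  $z_l<u_l$ and $l$ is not free, then $z_{l+1}=z_l+1<u_{l+1}$.
  Continuing in this way we reach a free index, since otherwise $n=w$.

  For $u'\le u$ consider the finite subcomplex of $\wC$ spanned by the
  cells whose vertices all lie between $u'$ and $u$. Filter it by
  $z_1+\dotsb+z_w$. The graded piece at $z$ has a basis indexed by
  the subsets of $\{l\text{ free}\mid z_l<u_l\}$, and its differential
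  deletes an element with coefficient $\pm1$. For $z\ne u$ this set is
  nonempty by the claim, so the piece is the cone of an isomorphism
  and is acyclic. For $z=u$ it is a line in degree $0$. These
  subcomplexes exhaust $\wC$, and so $H_r(\wC)=0$ for $r>0$.

  In $H_0(\wC)$ one has $[z]=c_{z_l}[z+1_l]$ for $l$ even and free. By
  the claim we can go from any position $u$ to $\tau u$ by such steps.
  The steps with index $l=2,4,\dotsc,2w$ contribute the factors $c_j$
  with $u_l\le j<u_{l+2}$. Every residue $j$ modulo $2n$ occurs exactly
  once, so $[u]=\lambda[\tau u]$. Thus $\lambda\tau=1$ on $H_0(\wC)$.
  Either $\lambda=0$ and this group vanishes, or $\tau$ acts on it as
  the scalar $\lambda^{-1}\ne1$. In both cases $\tau-1$ is bijective
  on homology, and \eqref{eq:cover} finishes the proof.
\end{proof}

\begin{theorem}\label{thm:contractible}
  For even $n$ the variety $X$ is contractible. For even $n\ge4$ it is
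  diffeomorphic to $\bR^{2n}$.
\end{theorem}
\begin{proof}
  By \eqref{eq:ss} and the last two lemmas, the reduced homology of
  $X$ with coefficients in $\bF_p$ vanishes for every $p$. The integral
  homology of a variety is finitely generated, so $X$ is acyclic. By
  Corollary~\ref{cor:pi1} it is contractible. The theorem of Ramanujam
  and Dimca says that a smooth contractible complex affine variety of
  dimension $n\ge3$ is diffeomorphic to $\bR^{2n}$; see \cite{CD94}
  and \cite[Thm.~3.2]{Zai98}.
\end{proof}

\section{A compactification with ample $K+D$}
\label{sec:compactification}

From now on the weights are admissible. We identify $x\in\bZ^{2n}$
with the character $\prod m_i^{x_i}$ of $T$ and define two polytopes
in $\bR^{2n}$:
\begin{displaymath}
  Q=\{x_i\ge0,\ x_i+x_{i+n}\le1\text{ for all }i\},\qquad
  \Pi=Q\cap\{\langle v_i,x\rangle\ge1\text{ for all }i\}.
\end{displaymath}
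The first is the polytope of $\mathcal O(1,\dotsc,1)$ on $(\bP^2)^n$.
The second contains $(\frac25,\dotsc,\frac25)$ in its interior. One of
these inequalities is \emph{tight} at $x$ if it is an equality there.
We call the edge $i$ tight if $\langle v_i,x\rangle=1$.

\begin{lemma}\label{lem:polytope}
  The polytope $\Pi$ has the following properties.
  \begin{enumerate}
  \item At each $x\in\Pi$, the inner normals of the tight inequalities
    lie in one cone of the normal fan of $Q$.
  \item These normals are linearly independent.
  \item For every vertex $j$ of the cycle, there is a point of $\Pi$
    at which all the edges other than $j-1$ and $j$ are tight.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (1) If the edge $i$ is tight then $x_i,x_{i+1}\le\frac13$. So each
  of the normals is a nonnegative combination of the vectors $e_i$
  with $x_i\le\frac13$ and the vectors $-e_i-e_{i+n}$ with
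  $x_i+x_{i+n}=1$. For every $i$, at most two of $e_i$, $e_{i+n}$,
  $-e_i-e_{i+n}$ are on this list.

  \smallskip
  (2) If $x_i+x_{i+n}=1$, then the larger of the two coordinates occurs
  in no other tight inequality. So the inequalities of this type may
  be disregarded. If all the edges were tight, then
  $x=W^{-1}(1,\dotsc,1)$ would be a nonzero integral point of
  $[0,\frac13]^{2n}$. Thus the tight edges form disjoint paths.

  The weight vectors of a path, together with $e_j$ for any single
  vertex $j$ of it, are linearly independent. It remains to exclude
  $x_s=x_r=0$ for two vertices $s<r$ of the same path. For $r=s+1$
  this is clear. Otherwise, the equations $b_{j+1}x_{j+1}=1-a_jx_j$
  give by induction $b_{s+1}\dotsm b_jx_j\in\bZ$. The last equation is
  $a_{r-1}x_{r-1}=1$. Hence $a_{r-1}$ divides $B$, contrary to
  $A-B=\pm1$.

  \smallskip
  (3) Say $j=0$. Define $\theta_1=\frac12$ and
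  $\theta_i=(a_i/b_i)(1-\theta_{i-1})$ for $2\le i\le2n-1$. As long as
  $0<\theta_{i-1}<1$, we have
  \begin{displaymath}
    |\theta_i-\tfrac12|\le|\theta_{i-1}-\tfrac12|+|a_i/b_i-1|.
  \end{displaymath}
  By admissibility all the $\theta_i$ lie in $(0,1)$. Put
  $x_0=\frac13$ and $x_i=\theta_i/a_i$. All the coordinates lie in
  $(0,\frac13]$, the edges $1,\dotsc,2n-2$ are tight, and the two edges
  at the vertex $0$ satisfy their inequalities.
\end{proof}

\begin{theorem}\label{thm:ample}
  There are a projective orbifold $\oX$ and a reduced divisor $D$, with
  normal crossings in the orbifold charts, such that:
  \begin{enumerate}
  \item $\oX\setminus D=X$, and the charts are \'etale over $X$.
  \item $K_{\oX}+D$ is ample.
  \item If $\nu$ is the least weight, then
    $(1-\frac1\nu)^n\,n!\le(K_{\oX}+D)^n<n!$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  Let $Y$ be the projective toric variety of $\Pi$. By
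  Lemma~\ref{lem:polytope} it is simplicial, and there is a toric
  morphism $\pi\colon Y\to(\bP^2)^n$ with components
  $[m_i:m_{i+n}:1]$. Let $F_i$ be the toric divisors of the rays $v_i$,
  and let $D_j$ be the remaining ones. We give $Y$ the standard charts
  $\bC^{2n}\to\bC^{2n}/G$ defined by the primitive generators of its
  rays.

  Define $\oX$ to be the preimage under $\pi$ of the product of the
  $n$ lines $m_i+m_{i+n}=1$. By Bertini's theorem, the preimage of a
  product of general lines meets every orbit of $Y$ transversally. Any
  such product is a $T$-translate of ours, so the same holds for
  $\oX$. In a chart, each coordinate stratum is \'etale over an orbit.
  Hence the preimage of $\oX$ in the chart is smooth and transversal
  to all the coordinate strata. So $\oX$ is an orbifold and
  $D=\sum D_j|_{\oX}$ has normal crossings.

  (1) The fan of $Y\setminus\bigcup D_j$ consists of cones spanned by
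  subsets of the basis $v_i$. So this variety is an open subset of the
  space $\bC^{2n}$ with coordinates $y_i$, and the charts are \'etale
  over it. By Lemma~\ref{lem:polytope}(2,3) it contains every set
  $\{y_{j-1}y_j\ne0\}=\{m_j\ne0\}$. These sets cover $X$.

  (2) Put $L=\pi^*\mathcal O(1,\dotsc,1)$ and $H=L-\sum F_i$. Since the
  minimum of $\langle v_i,x\rangle$ is $0$ on $Q$ and $1$ on $\Pi$, the
  $\bQ$-Cartier divisor $H$ is the ample divisor attached to $\Pi$. We
  have $K_Y+\sum F_i+\sum D_j\sim0$, so adjunction gives
  $K_{\oX}+D\sim H|_{\oX}$.

  (3) We compute on $\oX$, where $L^n=n!$. As $L$ is nef and $H$ is
  ample,
  \begin{displaymath}
    L^n-H^n=\Big(\sum F_i\Big)\cdot\sum_{r=0}^{n-1}L^rH^{n-1-r}
    \ge\Big(\sum F_i\Big)\cdot H^{n-1}>0 .
  \end{displaymath}
  On the other hand, $\Pi$ contains
  $\frac1{2\nu}(1,\dotsc,1)+(1-\frac1\nu)Q$. So $H-(1-\frac1\nu)L$ is
  $\bQ$-linearly equivalent to an effective toric divisor, whose
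  restriction to $\oX$ is effective. The same expansion now gives
  $H^n\ge(1-\frac1\nu)^nL^n$.
\end{proof}

\begin{example}
  For $n=2$ the surface $\oX$ is the weighted blowup of
  $\bP^1\times\bP^1$ at the four points of $\{0,1\}^2$, and
  $(K_{\oX}+D)^2=2-\sum 1/(a_ib_{i+1})$. Example~\ref{ex:weights} with
  $q=5$ gives
  \begin{displaymath}
    W=\begin{pmatrix}5&6&0&0\\0&5&26&0\\0&0&25&626\\4&0&0&625\end{pmatrix},
    \qquad
    (K_{\oX}+D)^2=2-\frac1{30}-\frac1{130}-\frac1{15650}-\frac1{2500}.
  \end{displaymath}
\end{example}

\section{The metrics, their volumes and holonomy}
\label{sec:metrics}

A system of \emph{quasi-coordinates} on a K\"ahler manifold
$(M,\omega_0)$ is a family of local biholomorphisms from the unit ball
to $M$ with two properties: the images of a fixed smaller ball cover
$M$, and the pullbacks of $\omega_0$ are uniformly equivalent to the
Euclidean metric and uniformly bounded in each $C^k$. We call a
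function \emph{tame} if its pullbacks are uniformly bounded in each
$C^k$. The analytic input is the following.

\begin{theorem}[Cheng--Yau \cite{CY80}, see also \cite{Kob84}]\label{thm:CY}
  Let $(M,\omega_0)$ be a complete K\"ahler manifold of dimension $n$
  with quasi-coordinates, and let $f$ be a tame real function. There
  is a tame $u$ such that $\omega=\omega_0+\ddbar u$ is uniformly
  equivalent to $\omega_0$ and $\omega^n=e^{u+f}\omega_0^n$.
\end{theorem}

\begin{corollary}\label{cor:KE}
  The variety $X$ has a complete K\"ahler metric $g$ with $\Ric=-g$ and
  bounded curvature, of volume $(2\pi)^n(K_{\oX}+D)^n/n!$.
\end{corollary}
\begin{proof}
  This is Kobayashi's argument \cite{Kob84}, carried out in orbifold
  charts; compare \cite{Kob85,TY87}. Choose smooth Hermitian metrics
  on the orbifold line bundles $\mathcal O(D_j)$, with canonical
  sections $s_j$. By ampleness there is an orbifold volume form $V$ on
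  $\oX$ such that $\Theta=\ddbar\log(V/\prod\|s_j\|^2)$ extends to an
  orbifold K\"ahler form in the class $2\pi c_1(K_{\oX}+D)$. Following
  Carlson and Griffiths \cite{CG72}, put
  \begin{displaymath}
    \rho_j=-\log\|s_j\|^2,\qquad
    \Psi=\frac{V}{\prod_j\|s_j\|^2\rho_j^2},\qquad
    \omega_0=\ddbar\log\Psi .
  \end{displaymath}
  Then
  \begin{displaymath}
    \omega_0=\Theta+2\sum_j\left(
      \frac{\sqrt{-1}\,\partial\rho_j\wedge\bar\partial\rho_j}{\rho_j^2}
      -\frac{\ddbar\rho_j}{\rho_j}\right),
  \end{displaymath}
  where the forms $\ddbar\rho_j$ extend smoothly to the charts. After
  multiplying the norms by a small constant we have
  $\omega_0\ge\Theta/2$. In a chart where $D=\{z_1\dotsm z_r=0\}$, the
  form $\omega_0$ is equivalent to the product of the Poincar\'e metrics
  of $r$ punctured discs and a Euclidean metric. So it is complete
  and has finite volume.

  The local computation of \cite{Kob84} shows that the universal covers
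  of these punctured polydiscs supply quasi-coordinates in which
  $f=\log(\Psi/\omega_0^n)$ is tame. Finitely many charts cover $\oX$,
  and they are \'etale over $X$. Composing with them, we get
  quasi-coordinates on $X$ with the same property.
  Theorem~\ref{thm:CY} now gives a complete metric $\omega$ of bounded
  curvature with $\omega^n=e^u\Psi$, and so $\Ric(\omega)=-\omega$.

  We have $\omega=\Theta+\ddbar\psi$ with $\psi=u-2\sum\log\rho_j$,
  and both $\Theta$ and $d\psi$ are bounded with respect to $\omega$.
  Hence $\omega^n-\Theta^n=d\eta$ with $\eta$ and $d\eta$ bounded, and
  therefore integrable. On a complete manifold this implies
  $\int d\eta=0$ by Gaffney's theorem \cite{Gaf54}. Thus
  $\int_X\omega^n=(2\pi)^n(K_{\oX}+D)^n$.
\end{proof}

To see that these metrics are irreducible, we use the entire curves
of $X$, i.e.\ the images of nonconstant holomorphic maps $\bC\to X$.

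\begin{lemma}\label{lem:entire}
  The union of the entire curves of $X$ is $\bigcup E_i$.
\end{lemma}
\begin{proof}
  Along an entire curve, all the zeros of $m_i$ and of $1-m_i=m_{i+n}$
  have multiplicity at least $3$, and $m_i$ omits $\infty$. Since
  $\frac23+\frac23+1>2$, Nevanlinna's ramification theorem shows that
  $m_i$ is constant. So the curve lies in a fibre of $t$, and it cannot
  meet $U$.

  Conversely, let $y\in X\setminus U$. The set
  $\sigma=\{i\mid m_i(y)=0\}$ is nonempty and one-sided. The torus
  $T_\sigma$ does not change any of the values $m_i(y)$, so the orbit
  $T_\sigma y$ lies in $X$. In the notation of \eqref{eq:split}, the
  coordinates $y_i$ with $i\notin J$ are nonzero and
  $\dim G_\sigma>0$. So this orbit is a torus of positive dimension.
\end{proof}

\begin{theorem}\label{thm:holonomy}
  The metric $g$ has holonomy $U(n)$.
\end{theorem}
\begin{proof}
  The manifold $X$ is complete and simply connected. If its holonomy is
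  reducible, then by de Rham's theorem $X=X_1\times X_2$
  holomorphically and isometrically, with $\dim X_r>0$. Both factors
  are complete, simply connected and of finite volume. Let
  $Z_r\subset X_r$ be the union of the entire curves. By
  Lemma~\ref{lem:entire},
  \begin{displaymath}
    \bigcup E_i=(Z_1\times X_2)\cup(X_1\times Z_2).
  \end{displaymath}
  Restricting to the two slices through a point of $U$, we see that
  $Z_1$ and $Z_2$ are analytic subsets. Thus each $E_i$ is the preimage
  of a divisor on one of the factors. Preimages from different factors
  intersect, whereas $E_i\cap E_{i+n+1}=\emptyset$ and, for the same
  reason, $E_i\cap E_{i+n}=\emptyset$. It follows that all the $E_i$
  come from the same factor, say $X_1$.

  Some slice $\{x\}\times X_2$ then lies in $U$. It lifts to the
  universal cover of $U$, which is a polydisc. Hence $X_2$ has a
  nonconstant bounded holomorphic function. This function is square
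  integrable, while square integrable harmonic functions on a complete
  manifold are constant \cite{Yau76}. This contradiction shows that
  $g$ is irreducible.

  A simply connected symmetric space with negative Ricci curvature has
  infinite volume, so $g$ is not symmetric. By Berger's classification
  \cite[Ch.~10]{Bes87}, an irreducible nonsymmetric K\"ahler metric on
  a simply connected manifold is Ricci-flat or has holonomy $U(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $X_q$ be the variety with the weights of
  Example~\ref{ex:weights}, and let $g_q$ be the metric of
  Corollary~\ref{cor:KE}. Theorem~\ref{thm:contractible} gives the
  topology of $X_q$, and Theorem~\ref{thm:holonomy} gives the holonomy.
  By Theorem~\ref{thm:ample}(3),
  \begin{displaymath}
    (2\pi)^n\Big(1-\frac1{q-1}\Big)^n\le\vol(X_q,g_q)<(2\pi)^n .
  \end{displaymath}
  So along a subsequence of $q\to\infty$ the volumes strictly increase
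  to $(2\pi)^n$.
\end{proof}

\begin{remark}\label{rem:limits}
  Both restrictions on $n$ are forced for this construction. By the
  proof of Lemma~\ref{lem:entire}, the set $X\setminus U$ is a union of
  strata on which tori act without fixed points. So the Euler
  characteristic of $X$ equals that of $U$, which is $(-1)^n$, and $X$
  is not contractible for odd $n$. For $n=2$, Ramanujam \cite{Ram71}
  proved that a smooth algebraic surface homeomorphic to $\bR^4$ is
  isomorphic to $\bC^2$, and Lemma~\ref{lem:entire} rules this out for
  $X$. We do not know whether $\bR^m$ has a complete Einstein metric of
  finite volume for $m=4$, or for $m\ge5$ not divisible by $4$.
\end{remark}

\end{document}
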